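\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\Symp}{\mathcal C}

\begin{document}

\begin{center}
{\Large\bf Big monodromy, homogeneous dynamics\\[2mm]
and the symplectic cone\\[2mm] of complete intersection surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be a smooth complete intersection surface of general type, of any
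multidegree, with canonical class $K$. A conjecture of T.-J.~Li predicts that
every class $e\in H^2(X,\R)$ with $e^2>0$ and $K\cdot e\neq0$ contains a
symplectic form. We prove this for all $e$ outside a union of rational
$2$-planes through $K$, finite in number up to diffeomorphisms of $X$.
In particular, the symplectic cone is dense in the positive cone, which settles
the weak form of the conjecture for these surfaces. The same holds for other
surfaces with big monodromy. We construct two open sets of planes on which the
conjecture is true, and apply the theorems of Ratner and Mozes--Shah.
We do not decide the conjecture on the remaining planes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a closed oriented four-manifold. A class in $H^2(X,\R)$ is called
{\bf symplectic} if it contains a symplectic form inducing the given orientation.
These classes form the {\bf symplectic cone} $\Symp(X)$, an open subset of the
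{\bf positive cone} $\Pos(X)=\{e:\ e^2>0\}$. Li and Liu \cite{LL1} determined it
when $b^+=1$; for minimal manifolds their answer is as follows.

\begin{theorem}\label{LiLiu}
If $X$ is a minimal symplectic four-manifold with $b^+=1$, then
$\Symp(X)=\Pos(X)$.
\end{theorem}

For $b^+>1$ there is a further constraint. Let $X$ be a minimal surface of
general type with $p_g>0$ and canonical class $K$. Every symplectic form on $X$
has canonical class $\pm K$ \cite{Wi,FM}, and pairs positively with its own
canonical class \cite{T1}. Thus $\Symp(X)$ misses the hyperplane $K^\perp$.
Li asked whether it misses anything else (\cite[Question 4.9]{Li}, stated as a
conjecture in \cite{DL1,DL2}). For surfaces of general type the statement is this.

\begin{conjecture}\label{conj}
If $X$ is a minimal surface of general type with $p_g>0$, then
$\Symp(X)=\Pos(X)\setminus K^\perp$.
\end{conjecture}

Its weak form, studied by Hamilton \cite{Ha} for the elliptic surfaces $E(n)$,
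says that $\Symp(X)$ is dense in $\Pos(X)$. The symplectic cone is known for K3
surfaces \cite{Li}, for torus bundles over the torus \cite{Ge}, and for relatively
minimal elliptic surfaces of positive Euler number \cite{DL2}. We know of no
published determination of the cone, or of its closure, for a surface of general
type with $p_g>0$. K\"ahler classes are far from sufficient here, since they
satisfy $(K\cdot e)^2\geq K^2e^2$ by the Hodge index theorem (see \cite{Dr}).

In this paper we treat surfaces with many diffeomorphisms. Put $V=K^\perp\subset
H^2(X,\R)$ and let $V_\Z\subset V$ be the lattice of integral classes.

\begin{definition}
Let $\Gamma\subset O(V_\Z)$ be the group induced by the orientation-preserving
diffeomorphisms of $X$ which fix $K$. We say that $X$ has {\bf big monodromy} if
$\Gamma$ has finite index in $O(V_\Z)$ (compare \cite{FMM}).
\end{definition}

\begin{theorem}\label{main}
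Let $X$ be a surface of general type with $b_1=0$, $p_g>0$ and $h^{1,1}\geq4$.
Assume that $X$ has big monodromy and is deformation equivalent to a surface of
Picard number one. Then there are finitely many vectors $v_1,\dots,v_l\in V_\Z$
such that every class in $\Pos(X)\setminus K^\perp$ is symplectic, unless it lies
in one of the planes
\[
\R K+\R\gamma v_i,\qquad \gamma\in\Gamma,\quad 1\leq i\leq l .
\]
\end{theorem}

We call these planes {\bf exceptional}. The main examples are given by the next
statement.

\begin{corollary}\label{ci}
Let $X$ be either
\begin{itemize}
\item[(a)] a smooth complete intersection surface of general type in a projective
space, or
\item[(b)] a smooth member of $|kL|$, where $L$ is an ample line bundle on a
smooth projective threefold with $b_1=0$ and $b_2=1$, and $k$ is large.
\end{itemize}
There is a number $N$, depending only on the deformation class of $X$, with the
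following property. A class $e$ with $e^2>0$ and $K\cdot e\neq0$ is symplectic,
unless its projection to $K^\perp$ is a non-zero multiple of an integral vector $v$
with $|v^2|\leq N$. In particular, $\Symp(X)$ is dense in $\Pos(X)$ and has exactly
two connected components.
\end{corollary}

\noindent{\bf Idea of proof:} Call $v\in V$ {\bf good} if every class
$e\in\R K+\R v$ with $e^2>0$ and $K\cdot e\neq0$ is symplectic. We show that all
vectors close to the real part of a holomorphic two-form are good, by writing down
symplectic forms. We show that all vectors close to a non-zero $(1,1)$-class in $V$
are good, by inflating along pseudoholomorphic curves which exist for some member
of a $(b^+-1)$-dimensional family. The complement of the interior of the set of
good vectors is therefore a proper closed $\Gamma$-invariant subset in each of the
quadrics $v^2=\pm1$. Such a subset consists of finitely many orbits.

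\begin{remark}
The weak form of Conjecture \ref{conj} is thus proved for all these surfaces. The
full conjecture is not: our method does not decide it on the exceptional planes,
and gives no effective value of $N$. We do not claim that these planes contain a
counterexample.
\end{remark}

The dynamical statement is the following one. It is a consequence of known
theorems on unipotent flows.

\begin{theorem}\label{dyn}
Let $V_\Z$ be a lattice of signature $(p,q)$ with $p\geq2$, $q\geq3$, let
$V=V_\Z\otimes\R$, and let $\Gamma\subset O(V_\Z)$ have finite index.
\begin{itemize}
\item[(i)] Let $Q$ be one of the quadrics $\{v^2=1\}$, $\{v^2=-1\}$, and let
$Z\subsetneq Q$ be closed and $\Gamma$-invariant. Then $Z$ is a finite union of
$\Gamma$-orbits, and every point of $Z$ spans a rational line.
\item[(ii)] If $v^2=0$ and $v$ does not lie on a rational line, then $0$ belongs to
the closure of $\Gamma v$.
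\end{itemize}
\end{theorem}

Ratner's theorem was applied to monodromy orbits by Verbitsky \cite{Ve}, and to
symplectic classes by Entov and Verbitsky \cite{EV}. The passage from non-density
to finiteness through the Mozes--Shah theorem is the argument by which Amerik and
Verbitsky bound the walls of hyperk\"ahler K\"ahler cones \cite{AV1,AV2}. On the
symplectic side, wall-crossing and inflation are combined in \cite{Bi,Mc2,LL1} for
$b^+=1$; we use the family version of wall-crossing, due to Li and Liu \cite{LL2}.
Deformations of a K\"ahler structure by holomorphic two-forms appear in
\cite{Dr,LP}.

Theorem \ref{dyn} is proved in Section \ref{sec-dyn}. Theorem \ref{main} and
Corollary \ref{ci} are proved in Section \ref{sec-symp}.

\section{Homogeneous dynamics on quadrics}\label{sec-dyn}

Let $G=SO^+(V)$ be the identity component of $O(V)$. Replacing $\Gamma$ by
$\Gamma\cap G$, we may assume that it is a lattice in $G$ \cite{BHC}. We need three
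results.

\begin{itemize}
\item[(R)] (Ratner \cite{Ra}.) Let $H\subset G$ be generated by unipotent
one-parameter subgroups. The closure of an $H$-orbit in $\Gamma\backslash G$ is an
orbit of a closed connected subgroup $L\supset H$, and carries an $L$-invariant
probability measure.

\item[(MS)] (Mozes--Shah \cite[Theorem 1.1]{MoS}.) Let $\mu_i$ be probability
measures on $\Gamma\backslash G$, each invariant and ergodic under a unipotent
one-parameter subgroup. Suppose that they converge to a probability measure $\mu$.
Then the support of $\mu$ is an orbit $xL$ of a closed connected subgroup, and there
are $g_i\to1$ such that $\operatorname{supp}\mu_i\subset xLg_i$ for large $i$.

\item[(DM)] (Dani--Margulis \cite{DM}.) For each $\varepsilon>0$ there is a compact
set $C\subset\Gamma\backslash G$ with the following property. If $U$ is a unipotent
one-parameter subgroup and $gUg^{-1}$ lies in no proper rational parabolic subgroup,
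then the trajectory $\Gamma gU$ asymptotically spends a fraction at least
$1-\varepsilon$ of its time in $C$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{dyn}]
(i) The group $G$ is transitive on $Q$. Fix $v_0\in Q$ and let
$H=SO^+(v_0^\perp)$. Since $v_0^\perp$ is indefinite of dimension at least four, $H$
is semisimple without compact factors. The $H$-module
$\mathfrak g/\mathfrak h\cong v_0^\perp$ is irreducible and non-trivial. Hence $H$ is
a maximal connected subgroup of $G$, and is open in its normalizer.

Consider the proper closed $H$-invariant subset
\[
Z'=\{\Gamma g:\ gv_0\in Z\}\subset\Gamma\backslash G .
\]
By (R) and maximality, every $H$-orbit $\Gamma gH\subset Z'$ is closed and has finite
volume. So $\Gamma\cap gHg^{-1}$ is a lattice in $gHg^{-1}$. By the Borel density
theorem these two groups have the same fixed subspace in $V$, namely $\R gv_0$. This
line is therefore rational.

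It remains to see that $Z'$ contains only finitely many $H$-orbits. Suppose that it
contains a sequence of distinct ones, with invariant probability measures $\mu_i$.
Choose a unipotent one-parameter subgroup $U\subset H$ with non-trivial projection to
each simple factor. By Moore's ergodicity theorem each $\mu_i$ is $U$-ergodic.

No mass escapes to infinity. Indeed, a proper rational parabolic subgroup preserves a
non-zero rational isotropic subspace $W$. The group $gHg^{-1}$ preserves no such
subspace, and $H$ is generated by the conjugates of $U$. So the elements $h\in H$ for
which $ghUh^{-1}g^{-1}$ preserves $W$ form a proper analytic subset of $H$. There are
countably many $W$, so (DM) applies to $\mu_i$-almost every point. The ergodic theorem
gives $\mu_i(C)\geq1-\varepsilon$ for all $i$.

A subsequence of the $\mu_i$ thus converges to a probability measure, whose support is
contained in $Z'$. Take $x$, $L$ and $g_i$ as in (MS). Then $L\neq G$. The orbit
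$xLg_i$ of $g_i^{-1}Lg_i$ contains an $H$-orbit, so $H\subset g_i^{-1}Lg_i$, and
equality holds by maximality. Consequently $\operatorname{supp}\mu_i=xg_iH$ for large
$i$. For large $i,j$ the element $g_i^{-1}g_j$ normalizes $H$ and is close to $1$, so
it belongs to $H$. Then $\mu_i=\mu_j$, a contradiction.

(ii) Now let $H$ be the identity component of the stabilizer of $v$. It is the
semidirect product of $SO^+(p-1,q-1)$ and a unipotent group, so it is generated by
unipotents. As an $SO^+(p-1,q-1)$-module, $\mathfrak g/\mathfrak h$ is the sum of a
trivial line and the irreducible module given by the opposite nilradical. The two
nilradicals generate $\mathfrak g$. Hence the only connected group strictly between $H$
and $G$ is the identity component of the stabilizer of the line $\R v$. That group is
not unimodular and has no lattice.

By (R), the $H$-orbit of the identity coset is either dense, or closed of finite volume.
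In the second case $\R v$ is rational as before, by the Borel density theorem for groups
generated by unipotents. In the first case $\Gamma v$ is dense in $Gv$, which contains
all positive multiples of $v$.
\end{proof}

\section{The symplectic cone of a surface of general type}\label{sec-symp}

\subsection{Surfaces of Picard number one}

The statement of Theorem \ref{main} depends only on the oriented manifold $X$ and the
class $K$. Until the end of its proof we therefore assume that $X$ has Picard number
one. Then $K$ is ample, and the real class of every curve is a positive multiple of $K$.
We identify homology and cohomology by Poincar\'e duality.

Let $I$ be the complex structure, and $g$ a K\"ahler metric whose form $\omega$
represents $K$. Denote by $E$ the space of real parts of holomorphic two-forms. Its
dimension is
\[
m=2p_g=b^+-1 .
\]
Its elements are closed, self-dual and pointwise orthogonal to $\omega$. We also regard
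$E$ as a positive subspace of $V$, and let $S=\{u\in E:\ u\cdot u=1\}$. The symbol $|u|$
denotes the pointwise norm.

A non-degenerate two-form $\eta$ and the metric $g$ determine, by polar decomposition, an
$\eta$-compatible almost complex structure $J_\eta$. It depends smoothly on $\eta$, and
$J_\omega=I$. If $\eta$ is self-dual, then $J_\eta$ is the orthogonal structure whose
fundamental form is a positive multiple of $\eta$. It follows that
\begin{equation}\label{tame}
\text{for self-dual $\eta,\eta'$ with $\langle\eta,\eta'\rangle>0$, the form $\eta'$ tames
$J_\eta$.}
\end{equation}

\begin{lemma}\label{vanish}
Let $v\in V$. There are $\delta>0$ and closed two-forms $a_u$ in the class $v$, depending
smoothly on $u\in S$, such that $a_u=0$ on the set $\{|u|\leq\delta\}\subset X$.
\end{lemma}

\begin{proof}
The zero set $Z_u$ of $u$ is the support of a canonical divisor. The class $v$ has degree
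zero on each of its components, so it restricts to zero in $H^2(Z_u,\R)$. A representative
of $v$ is therefore exact on a neighbourhood which deformation retracts to $Z_u$.
Subtracting the differential of a cut-off primitive, we obtain a representative vanishing
near $Z_u$. It also vanishes near $Z_{u'}$ for $u'$ close to $u$. Combine these
representatives by a partition of unity on $S$. The resulting family vanishes on a
neighbourhood of $\{(u,z):\ u(z)=0\}$ in $S\times X$, and compactness gives $\delta$.
\end{proof}

\subsection{Good vectors of positive square}

\begin{proposition}\label{positive}
Every $u\in S$ has a neighbourhood in $V$ consisting of good vectors.
\end{proposition}

\begin{proof}
Apply Lemma \ref{vanish} to a basis of $V$. We get $\delta>0$ and a linear choice of closed
representatives $a(w)$, $w\in V$, vanishing on $\{|u|\leq\delta\}$. Take $w$ so small that
$|a(w)|<\delta/2$ everywhere. For $\lambda\neq0$ consider
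\[
\eta=\lambda\omega+u+a(w).
\]
Where $|u|\leq\delta$, this form is self-dual and non-zero. Elsewhere its self-dual part has
norm greater than $\delta/2$ and its anti-self-dual part has norm less than $\delta/2$. Thus
$\eta\wedge\eta>0$, and $\lambda K+u+w$ is symplectic. So are its non-zero multiples and the
non-zero multiples of $K$. Hence $u+w$ is good.
\end{proof}

\subsection{Pseudoholomorphic curves in families}

To treat vectors of negative square we must produce symplectic forms of arbitrarily small
volume. In this subsection we set up the two tools for that.

Let $D$ be a closed disc of dimension $m$. Let $\omega_b$, $b\in D$, be a smooth family of
symplectic forms with canonical class $K$, and $J_b$ a smooth family of compatible almost
complex structures. Call a class $A\in H^2(X,\R)$ {\bf admissible} if
\[
A\neq0,\qquad A^2\geq0,\qquad A\cdot[\omega_b]<0\ \text{ for all } b\in\partial D .
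\]
Choose a continuous family of maximal positive subspaces $H_b\subset H^2(X,\R)$ with
$[\omega_b]\in H_b$. Let $A_b^+$ be the orthogonal projection of $A$ to $H_b$. Then
\begin{equation}\label{section}
s(b,r)=A_b^+-r[\omega_b]
\end{equation}
is a section of a bundle of rank $m+1$ over $D\times[0,\infty)$. If $A$ is admissible, $s$
has no zeros for $r=0$, for $b\in\partial D$, or for large $r$. Let $\deg A\in\Z/2$ be its
degree, the number of zeros of a generic perturbation. The space of choices of $H_b$ is
contractible, so $\deg A$ does not depend on them. It is constant along paths of admissible
classes.

The following is a form of the family wall-crossing formula of \cite{LL2}; see also
\cite{Kr}. We give the argument in the relative case that we need.

\begin{proposition}\label{wall}
Let $A$ be an integral admissible class with $A^2>0$ and $\deg A=1$. For every sufficiently
large integer $k$ there is $b\in D$ such that $kA$ is the class of a $J_b$-holomorphic curve,
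possibly reducible and with multiplicities.
\end{proposition}

\begin{proof}
Let $L$ be a Hermitian line bundle with $c_1(L)=kA$. Twist the canonical $\mathrm{spin}^c$
structure by $L$, and use the metric $\omega_b(\cdot,J_b\cdot)$. In Taubes' form, the
Seiberg--Witten equations for a connection $a$ on $L$ and a spinor $\Phi$ are
\begin{equation}\label{sw}
D_a\Phi=0,\qquad F_a^+=q(\Phi)-2\pi i\,r\,\omega_b ,
\end{equation}
where $q$ is the usual quadratic map and $r\geq0$. We use three standard facts about them.

\begin{itemize}
\item[(1)] For $r$ in a bounded interval the solution space is compact modulo gauge, and
$\|F_a^+\|_{L^2}$ is bounded independently of $L$. Thus $c_1(L)^2$ is bounded above if a
solution exists \cite{Wi,KM}.
\item[(2)] There is $r_0$, independent of $L$, such that \eqref{sw} has no solution when
$r\geq r_0$ and $c_1(L)\cdot[\omega_b]<0$ \cite{T1}. The constant depends only on a bound for
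the Nijenhuis tensors.
\item[(3)] If \eqref{sw} has solutions at $(b_j,r_j)$, with $b_j\to b$ and $r_j\to\infty$,
then $c_1(L)$ is the class of a $J_b$-holomorphic curve. This is Taubes' compactness theorem
\cite{T2}, whose estimates are uniform in a compact smooth family; see \cite{Liu} for its use
in families.
\end{itemize}

Take $k$ so large that by (1) there are no solutions with $r\leq r_0$, and that
$d=k^2A^2-kK\cdot A\geq0$. By (2) there are then no solutions over
$\partial D\times[0,\infty)$. By (3) it is enough to show that for every large $R$ there is a
solution with $r=R$. Suppose that there is none. Then there are no solutions over the
boundary of $D\times[0,R]$.

Take for $H_b$ the space of self-dual harmonic forms. A solution with $\Phi=0$ exists exactly
when $kA_b^+=r[\omega_b]$, and it is unique up to gauge since $b_1=0$. Add a small generic
perturbation to the curvature equation, supported in the interior of $D\times[0,R]$. Since
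$\deg(kA)=1$ and $R$ is large, the number of reducible solutions is now finite and odd. The
complex index of the Dirac operator is $\nu=(d+b^++1)/2\geq1$. The irreducible solutions
modulo gauge form a manifold of dimension $d+b^+=2\nu-1$, and each reducible has a
neighbourhood which is a cone over $\C P^{\nu-1}$.

Removing these cones, we get a compact manifold bounded by an odd number of copies of
$\C P^{\nu-1}$. The first Chern class of the base-point circle bundle restricts to a
generator on each copy. Its $(\nu-1)$-th power therefore has odd value on the boundary, which
is impossible.
\end{proof}

The second tool is inflation \cite{LM,Mc2}: if $\Sigma$ is an embedded connected
$\omega'$-symplectic surface with $\Sigma^2\geq0$, then $[\omega']+t[\Sigma]$ is symplectic for
all $t\geq0$. The form is changed only in a small neighbourhood of $\Sigma$. We use the
following standard consequence.

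\begin{lemma}\label{inflate}
Let a symplectic form $\omega'$ tame $J$. Let $C_i$ be distinct irreducible $J$-holomorphic
curves with $C_i^2\geq0$, and let $m_i$ be positive integers. Then
$[\omega']+t\sum m_i[C_i]$ is symplectic for all $t\geq0$.
\end{lemma}

\begin{proof}
By \cite{Mc1}, a small perturbation makes $\bigcup C_i$ an immersed $\omega'$-symplectic
surface with only positive transverse double points. Such a point can be made
$\omega'$-orthogonal \cite[Lemma 2.3]{Go}, and then smoothed symplectically. Smooth the
self-intersections of each $C_i$. The resulting embedded surface has normal bundle of degree
$C_i^2\geq0$, and this bundle has a section with only positive transverse zeros. Use small
multiples of the section to form $m_i$ nearby copies, and put all the copies in general
position. They are symplectic and meet positively. Smoothing again, we obtain an embedded
symplectic surface in the class $\sum m_i[C_i]$. Each of its connected components has
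non-negative square, and we inflate along each of them.
\end{proof}

\subsection{Good vectors of negative square}

\begin{proposition}\label{boundary}
Let $v\in V$ be of type $(1,1)$, and suppose that $n=K+v$ satisfies $n^2\geq0$. Then $n$ has a
neighbourhood in $H^2(X,\R)$ in which every class of positive square is symplectic.
\end{proposition}

\begin{proof}
For $v=0$ this is the openness of $\Symp(X)$. So let $v\neq0$; then $v^2<0$.

\medskip\noindent{\bf Step 1: curves of small area.}
Choose a $C^0$-neighbourhood $\mathcal N$ of $I$ such that all two-forms sufficiently close to
$\omega$ tame all $J\in\mathcal N$. There is then an open cone $\mathcal U\subset H^2(X,\R)$
containing $K$, each class of which has a representative taming all $J\in\mathcal N$.

For $J\in\mathcal N$, the $J$-holomorphic curves $C$ with $K\cdot C\leq m$ have uniformly bounded
$g$-area. Their real classes therefore lie in a fixed finite set. The forms $u\in S$ vanish on
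$I$-complex lines, so $|u\cdot C|\leq\mathrm{const}\cdot\|J-I\|_{C^0}$. After shrinking
$\mathcal N$, every class that occurs is orthogonal to $E$. It is then an integral $(1,1)$-class,
hence a positive multiple of $K$. Thus
\begin{equation}\label{small}
J\in\mathcal N,\quad C\text{ a $J$-holomorphic curve},\quad K\cdot C\leq m
\quad\Longrightarrow\quad C^2>0 .
\end{equation}
Fix $\rho>0$ such that $J_{\omega+cu}\in\mathcal N$ for all $u\in S$ and $0\leq c\leq\rho$.

\medskip\noindent{\bf Step 2: the family.}
Let $a_u$ and $\delta$ be given by Lemma \ref{vanish} for the class $v$. Consider the compact set
\[
Y=\{(u,z)\in S\times X:\ |u(z)|\geq\delta\}.
\]
On $Y$ the form $\lambda\omega+\rho u$ is non-degenerate for all $\lambda\in[0,1]$, and by
\eqref{tame} its almost complex structure is tamed by $\rho u$. By compactness we can choose $t>0$
so small that $\rho^2+t^2v^2>0$ and the following holds on $Y$: for $\lambda\in[0,1]$ and
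$\tau\in[0,t]$, the form
\begin{equation}\label{forms}
\lambda\omega+\rho u+\tau a_u
\end{equation}
has positive square, and its almost complex structure is tamed by $\rho u+ta_u$. Next choose
$\lambda_1\in(0,1)$ so small that
\[
\eta_u=\lambda_1\omega+\rho u+ta_u
\]
still tames all these structures on $Y$, and that
\begin{equation}\label{negative}
[\eta_u]\cdot n=\lambda_1K^2+tv^2<0 .
\end{equation}
Outside $Y$ we have $a_u=0$, and \eqref{tame} applies directly. It follows that for
$\lambda\in[\lambda_1,1]$ and $\tau\in[0,t]$ the form \eqref{forms} is symplectic on all of $X$, and
its almost complex structure is tamed by $\eta_u$.

Let $D$ be the unit ball of $E$. Write its points as $b=xu$ with $0\leq x\leq1$ and $u\in S$. Put
\[
\omega_b=\lambda(x)\,\omega+f(x)\,u+\tau(x)\,a_u ,
\]
where the smooth functions $f,\lambda,\tau$ satisfy:
\begin{itemize}
\item $f(x)=\rho x$ near $0$, $\ 0<f\leq\rho$ for $x>0$, and $f=\rho$ for $x\geq1/2$;
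\item $\lambda=1$ and $\tau=0$ for $x\leq1/2$;
\item $\lambda_1\leq\lambda\leq1$ and $0\leq\tau\leq t$, with $\lambda(1)=\lambda_1$ and $\tau(1)=t$.
\end{itemize}
This is a smooth family of symplectic forms, with $\omega_0=\omega$ and $\omega_u=\eta_u$ on the
boundary. Let $J_b$ be a small generic perturbation of the family $J_{\omega_b}$ among compatible
structures. It has three properties.
\begin{itemize}
\item[(a)] $J_b\in\mathcal N$ for $x\leq1/2$.
\item[(b)] $\eta_u$ tames $J_b$ for $x\geq1/2$.
\item[(c)] Every irreducible $J_b$-holomorphic curve $C$ satisfies $C^2-K\cdot C\geq-m$.
\end{itemize}
For (c), let $h$ be the genus of the normalization of $C$. The index of $C$ is $2h-2-2K\cdot C$. It is
at least $-m$ in a generic $m$-dimensional family, while $2h-2\leq C^2+K\cdot C$ by adjunction
\cite{McS}.

If $x\leq1/2$ and $C^2\leq0$, then (c) gives $K\cdot C\leq m$, which contradicts (a) and
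\eqref{small}. So for $x\leq1/2$ every irreducible $J_b$-holomorphic curve has positive square.

\medskip\noindent{\bf Step 3: the degree.}
The class $n$ is admissible by \eqref{negative}. We claim that $\deg n=1$. Write
\[
[\omega_b]=\lambda K+w_b,\qquad w_b=fu+\tau v .
\]
For $b\neq0$ we have $w_b^2>0$, by the choice of $t$. Take
\[
H_b=\R K\oplus\R w_b\oplus(E\cap u^\perp).
\]
This is an orthogonal sum of positive subspaces. It equals $\R K\oplus E$ for $0<x\leq1/2$, so it
extends continuously to $b=0$. The projection of $n$ is
\[
n_b^+=K+\kappa\,w_b,\qquad \kappa=\frac{\tau v^2}{w_b^2}\leq0 ,
\]
with $\kappa=0$ near $b=0$. At a zero of \eqref{section} we have $r\lambda=1$ and $(\kappa-r)w_b=0$. The
first equation gives $r>0$, and the second then gives $b=0$. Near the point $(0,1)$ the section is
\[
s(b,r)=(1-r)K-r\rho\,b .
\]
This zero is transverse, which proves the claim.

Let $O$ be a small open ball centred at $n$. The set $O\cap\{A^2\geq0\}$ is path connected and consists
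of admissible classes. So they all have degree $1$.

\medskip\noindent{\bf Step 4: inflation.}
Let $e\in O$ and $e^2>0$. For small $\varepsilon>0$ the class $e-\varepsilon K$ lies in $O$ and has
positive square. Approximating it, we find a rational class $A\in O$ with
\[
A^2>0,\qquad e-A\in\mathcal U .
\]
By Proposition \ref{wall}, some positive integral multiple $kA$ is the class of a $J_b$-holomorphic curve
$\sum m_iC_i$, for some $b=xu$. Since $[\eta_u]\cdot A<0$, property (b) forces $x<1/2$. Hence all $C_i$
have positive square, and $J_b\in\mathcal N$ is tamed by a closed form $\omega'$ in the class $e-A$. By
Lemma \ref{inflate} the class
\[
e=[\omega']+\frac1k\sum m_i[C_i]
\]
is symplectic.
\end{proof}

\begin{corollary}\label{negative-good}
Every non-zero $v\in V$ of type $(1,1)$ has a neighbourhood in $V$ consisting of good vectors.
\end{corollary}

\begin{proof}
For $w\in V$ with $w^2<0$ consider the compact segment
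\[
\Sigma_w=\{K+yw:\ y^2|w^2|\leq K^2\}.
\]
Every class of positive square in $\R K+\R w$ is a non-zero multiple of a point of $\Sigma_w$. By
Proposition \ref{boundary}, $\Sigma_v$ has a neighbourhood in which all classes of positive square are
symplectic. This neighbourhood contains $\Sigma_w$ for $w$ close to $v$.
\end{proof}

\subsection{Finiteness of the exceptional planes}

\begin{proof}[Proof of Theorem \ref{main}]
The space $V$ has signature $(2p_g,h^{1,1}-1)$, so Theorem \ref{dyn} applies. Let $\mathcal G\subset V$ be
the interior of the set of good vectors. It is invariant under $\Gamma$ and under non-zero scalars. By
Proposition \ref{positive} and Corollary \ref{negative-good}, it meets both quadrics $Q=\{v^2=\pm1\}$.
Apply Theorem \ref{dyn}(i) to $Q\setminus\mathcal G$. It shows that the vectors of non-zero square which
are not good lie on finitely many $\Gamma$-orbits of rational lines.

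Now let $v^2=0$, and suppose that $v$ does not lie on a rational line. Let $e=xK+yv$ with $x\neq0$. By
Theorem \ref{dyn}(ii), the orbit $\Gamma e$ comes arbitrarily close to the symplectic class $xK$. Since
$\Symp(X)$ is open and invariant under orientation-preserving diffeomorphisms, $e$ is symplectic. So $v$
is good.

Finally, the rational isotropic lines form finitely many $\Gamma$-orbits, by reduction theory \cite{Bo}.
Take for $v_1,\dots,v_l$ primitive generators of representatives of these orbits and of the orbits found
in the first paragraph.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ci}]
In both cases $K$ is ample, $p_g\geq4$, and $b_1=0$ by the Lefschetz theorem. Noether's formula and the
Bogomolov--Miyaoka--Yau inequality give
\[
h^{1,1}=10\chi(\mathcal O_X)-K^2\geq\chi(\mathcal O_X)\geq5 .
\]
A very general member of the family has Picard number one, by the Noether--Lefschetz theorem.

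The monodromy of the family is realized by orientation-preserving diffeomorphisms fixing $K$. For complete
intersections of general type it has finite index in $O(V_\Z)$, by the theorems of Beauville and Ebeling
\cite{Be,Eb1,Eb2}; see also \cite{FMM}. Their criterion says that the monodromy has finite index in the
orthogonal group of the vanishing lattice as soon as the vanishing cycles include those of the singularity
$x^3+y^3+z^4=0$. In case (b) a member with this singularity exists for large $k$, and the vanishing
lattice spans $V$ because the threefold has $b_2=1$. So $X$ has big monodromy in this case too.

Theorem \ref{main} now gives the first assertion, with $N=\max|v_i^2|$. The set $\Pos(X)\setminus K^\perp$
has two components, star-shaped about $K$ and $-K$. The cone $\Symp(X)$ is obtained from it by removing a
subset of a countable union of planes, each of codimension $b_2-2\geq2$. This gives the last assertion.
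\end{proof}

We end with a consequence for the minimal genus problem.

\begin{corollary}
Let $X$ be as in Theorem \ref{main}. Let $A$ be an integral class with $A^2>0$ and $K\cdot A\neq0$, lying
in no exceptional plane. For all large $k$, the minimal genus of a connected embedded surface in the class
$kA$ equals $1+\frac12\bigl(k^2A^2+k|K\cdot A|\bigr)$.
\end{corollary}

\begin{proof}
The lower bound is the adjunction inequality \cite{KM}. By Theorem \ref{main}, $A$ contains a symplectic
form. Its canonical class is the one of $\pm K$ which is positive on $A$. By Donaldson's theorem \cite{Do},
$kA$ is represented by a connected symplectic surface for large $k$, and this surface has the stated genus.
\end{proof}

\end{document}
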